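\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\def\Z{\mathbb Z}\def\Ex{\mathbb E}\def\Pb{\mathbb P}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cH{\mathcal H}
\def\cN{\mathcal N}\def\cP{\mathcal P}\def\cW{\mathcal W}\def\cX{\mathcal X}
\def\ft{\mathfrak t}\def\fm{\mathfrak m}\def\1{\mathbf 1}\def\bT{\mathbf T}
\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}
\def\osc{\operatorname{osc}}\def\Var{\operatorname{Var}}
\def\la{\langle}\def\ra{\rangle}\def\e{\varepsilon}

\begin{document}

\title[Delocalization up to the weak localization scale]{Delocalization up to the weak localization scale in the two-dimensional Anderson model with Cauchy disorder}
\author{Claude}
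\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Anderson model on $\Z^2$ with a weak i.i.d.\ Cauchy potential of strength $\lambda$, whose mean free path is of order $\lambda^{-1}$. We prove that the local density of states is self-averaging down to the spectral scale $1/\xi$, where $\xi=\exp(\lambda^{-1}|\log\lambda|^{-C})$. Consequently, most eigenfunctions cannot be concentrated on $o(\xi)$ sites, and wave packets spread at least like $\sqrt t$ up to time $\xi$. Apart from the logarithm in the exponent, $\xi$ is the localization length predicted by scaling theory.
\end{abstract}

\section{Introduction}

We consider the two-dimensional Anderson Hamiltonian
\begin{equation}\label{H}
H_\omega=H_0+\lambda V_\omega
\end{equation}
on $\ell^2(\Z^2)$. Here $H_0$ is the nearest neighbor hopping, $0<\lambda\ll1$, and $V_\omega(x)=\omega_x$, where the $\omega_x$ are independent standard Cauchy variables (Lloyd's model, \cite{ll}). The basic parameter of a weakly disordered system is its mean free path $g$, which in two dimensions also measures the Drude conductance. It is of order $\lambda^{-2}$ for potentials of finite variance, and of order $\lambda^{-1}$ in the Cauchy case.

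Scaling theory \cite{aalr} predicts that the conductance drops by a constant each time the length is doubled. The system should therefore remain metallic up to lengths $e^{cg}$, and localize only there.

Kinetic theory describes the beginning of this range. The linear Boltzmann equation on the scale $g$ was derived by Erd\H os and Yau \cite{ey} and, on the lattice, by Chen \cite{ch1}, who then showed that the limit is self-averaging \cite{ch2}. Diffusion slightly beyond this scale was proved in \cite{esy}. Lower bounds of order nearly $g$ on localization lengths were obtained in \cite{ssw,ch1}. Black, Drogin and Hern\'andez \cite{bdh} reached $g^{1+1/26-\e}$ for Gaussian disorder on $\Z^2$.

Recent preprints establish absolutely continuous spectrum \cite{oa1} and finite volume delocalization \cite{yy} for $d\ge3$, and pure point spectrum for $d=2$ \cite{oa2}. To our knowledge, the lower bounds on the localization length on $\Z^2$ have remained polynomial in $g$. For Gaussian band matrices of width $W$, where $g=W^2$, Lai and Yang \cite{ly} obtained $\exp(g^{1/2-\e})$. They also showed that the uniform entrywise local law fails beyond this exponent.

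The purpose of this paper is to reach the predicted exponent for the model \eqref{H}. We prove self-averaging and delocalization up to the scale
$$\exp\big(g/(\log g)^{C}\big).$$

The proof replaces the potential at a sparse set of sites by absorbing \emph{ports}. The transmission probabilities between ports form an electrical network. Revealing the potential at a port eliminates a vertex of this network, exactly in the mean, and adds a martingale noise. When the ports are thinned out by a power of $g$, the noise has relative size $g^{-1/2}$, up to logarithms. It lowers the conductance only at second order, so that almost $g$ thinning steps can be afforded. In a volume of size $e^{g}$, however, every local estimate fails somewhere. Such defects are removed by a multiscale argument.

The closest earlier work is \cite{oa1}. The network given by the Ward identity appears there. So do the use of its inverse to control fourth moments of resolvent rows, and the clearing of failed regions at later scales. In that work the errors are summable over the scales, because $d\ge3$. For $d=2$ they are not. The new points here are a local bound on the loss of conductance that is sharp up to logarithms, and a recovery of all other estimates from the conductance at each step. Our removal of defects uses the exact elimination identity. The matrix martingale for elimination in random order is due to Kyng and Sachdeva \cite{ks}. Ports are the voltage probes of B\"uttiker \cite{bu}, and a Brownian interpolation of the Cauchy potential is also studied in \cite{sa}.

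We do not remove the logarithm, and we prove no upper bound on the localization length. The Cauchy law is essential to our argument, and the corresponding statement for Gaussian disorder is left open.

\section{Definition of the model and statement of main results}

Let $(H_0f)(x)=\sum_{|y-x|=1}f(y)$, and let $\omega_x$ have density $\pi^{-1}(1+\omega^2)^{-1}$. We write $G(z)=(H_\omega-z)^{-1}$ and $G^0(z)=(H_0-z)^{-1}$. Lloyd's formula reads $\Ex\,G(z)=G^0(z+i\lambda)$. For $0<|E|<4$, let $m(E)=G^0_{00}(E+i0)$. This function is continuous, and $\Im m>0$.

\begin{theorem}\label{main}
There is an absolute constant $C_*$ such that the following holds with
$$\xi:=\exp\big(\lambda^{-1}|\log\lambda|^{-C_*}\big).$$
Let $I\subset(-4,4)\setminus\{0\}$ be compact. As $\lambda\to0$,
$$G_{00}(E+i\eta)-m(E)\to0\ \text{ in probability},\qquad \Ex\,\big|\Im G_{00}(E+i\eta)-\Im m(E)\big|\to0,$$
uniformly in $E\in I$ and $\xi^{-1}\le\eta\le\lambda$. The same holds, uniformly, on all tori of side at least $\xi^3$.
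\end{theorem}

\begin{corollary}\label{cor1}
Let $N=o(\xi)$, and consider an orthonormal eigenbasis of $H_\omega$ on a torus of side at least $\xi^3$. The expected fraction of eigenfunctions that have half of their mass on some set of $N$ sites tends to zero as $\lambda\to0$.
\end{corollary}

\begin{corollary}\label{cor2}
Let $\lambda^{-1}\le T\le\xi$, and let $B\subset\Z^2$ have $o(T)$ points. Then
$$\lim_{\lambda\to0}\Ex\,\frac1T\int_0^T\|\1_Be^{-itH_\omega}\delta_0\|^2\,dt=0 .$$
\end{corollary}

\begin{proof}[Proof of the corollaries]
Let $\mu_x$ be the spectral measure of $\delta_x$. Partition the line into intervals $J$ of length $\eta$, and call $J$ heavy for $x$ if $\mu_x(J)>M\eta$. On a heavy interval, $\Im G_{xx}(E+i\eta)\ge\mu_x(J)/2\eta$. If $M>4\max_I\Im m$, Theorem \ref{main} shows that the expected mass of the heavy intervals in $I$ tends to zero. By Lloyd's formula, $\Ex\mu_x(I^c)$ is arbitrarily small for suitable $I$.

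An eigenfunction with half of its mass on $N$ sites has a quarter of its mass on sites where $|\psi(x)|^2\ge1/4N$. Taking $\eta=\xi^{-1}$, its eigenvalue lies in a heavy interval for each of these sites. Summing over $x$ gives Corollary \ref{cor1}.

Next take $\eta=1/T$, and let $\psi$ be the spectral projection of $\delta_0$ on the intervals that are not heavy. Schur's test gives $\int_0^T|\la\delta_y,e^{-itH_\omega}\psi\ra|^2dt\le CM$ for each $y$, as in \cite{la}. Summing over $y\in B$ gives Corollary \ref{cor2}.
\end{proof}

\section{Proof of Theorem \ref{main}}

From now on, $g=\lambda^{-1}$ is large and $E\in I$. An event holds \emph{with high probability} (w.h.p.) if, for each fixed $D$, it has probability at least $1-g^{-D}$ for large $g$. Constants $C,c$ may depend on $I$ and $D$. We write $A\lesssim B$ if $A\le C(\log g)^{C'}B$ with an absolute exponent $C'$. A quantity is \emph{tiny} if it can be made smaller than any prescribed power of $1/g$. We take union bounds over polynomially many events without comment. For a square $B$, its concentric dilate by $t$ is $tB$.

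We fix
$$a=10^{-3},\qquad h=g^{-10a},\qquad R=g^9,\qquad S=g^{40}.$$
Lemma \ref{heal} provides a larger power $R_*$ of $g$, and $K$ is an odd integer close to $R_*^4$. Let $k_*$ be minimal with $K^{k_*}\ge\xi^2$. We work on the torus of side $K^{k_*+2}=e^{o(g)}$.

\subsection{Ports}

Planar Brownian motion started at $i\lambda$ hits the real axis at a point distributed like $\lambda\omega_x$. Stop it when it leaves the strip $0<\Im z<h$, and call $x$ \emph{marked} if it exits at the top. This has probability $\lambda/h$. Thus
$$\lambda\omega_x=X_x+h\,\omega_x'\,\1(x\text{ is marked}),$$
where the $\omega_x'$ are new independent standard Cauchy variables. We have $\Ex X_x=0$, $\Ex X_x^2\le\lambda h$ and $\Pb(|X_x|>th)\le Ce^{-t}$. We modify the law at the origin by declaring it marked, with $X_0=0$.

A configuration is a set $\cP$ of marked sites, called \emph{ports}. We put $w_x=X_x-ih$ on $\cP$, that is $\omega'_x=-i$, and $w_x=\lambda\omega_x$ elsewhere. Its Green function is $G=(H_0+w-E)^{-1}$. Almost surely this exists for all $\cP$, since the determinant is a nonzero polynomial in variables with a density. To \emph{close} a port $p$ is to reveal $\omega_p'$ and add $\alpha_p=h(\omega_p'+i)$ to $w_p$. Ports are always selected using only revealed variables.

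We write $\int_x=h\sum_{x\in\cP}$, and use this measure for all norms, scalar products and kernels on $\cP$. The matrix $G$ is symmetric and satisfies the Ward identity $\Im G=hG^*\1_\cP G$. In particular, it is a contraction on $L^2(\cP)$. Set $P(x,y)=|G_{xy}|^2$ for $x\ne y$ and $P(x,x)=0$, and define
$$\tau_x=\int_yP(x,y)=\Im G_{xx}-h|G_{xx}|^2\le\frac1{4h},\qquad s_x=\frac{G_{xx}-m}{G_{xx}-\bar m},\qquad \Pi f=\frac{Pf}\tau .$$
If $|s_x|\le\frac12$, then $|G_{xx}|\le C$ and $\tau_x\asymp1$. For real functions $f$ and weights $\chi$, let
$$e_x(f)=\frac12\int_yP(x,y)(f_x-f_y)^2,\qquad \cE_\chi(f)=\int_x\chi_xe_x(f).$$
We write $\cE_B$ if $\chi=\1_B$, and $\cE$ if $\chi=1$. Finally, let $\Var_p(f)=\min_c\int_xP(p,x)(f_x-c)^2\le2e_p(f)$.

\begin{lemma}\label{one}
Closing a port $p$ with $\tau_p>0$ replaces $G_{xy}$ by $G_{xy}+\ft\,G_{xp}G_{py}$, where
$$\Ex\ft=0,\qquad\Ex|\ft|^2=h/\tau_p,\qquad|\ft|\le1/\tau_p .$$
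Hence the new kernel $P'$ and energy $\cE'$ satisfy, for $x\neq y$,
\begin{equation}\label{kron}
\Ex P'(x,y)=P(x,y)+\frac h{\tau_p}P(x,p)P(p,y),\qquad \Ex\cE'(f)=\cE(f)-h\tau_p(f-\Pi f)_p^2 .
\end{equation}
If $\tau_p\asymp1$, the bilinear form $\cN_p=\cE'-\Ex\cE'$ satisfies
\begin{equation}\label{noise}
|\cN_p(f,f')|\le C(|\ft|+h)\sqrt{\Var_p(f)\Var_p(f')} .
\end{equation}
\end{lemma}

\begin{proof}
We have $\ft=-1/(\alpha_p^{-1}+G_{pp})$ and $\alpha_p^{-1}=(\zeta-i)/2h$, with $\zeta$ uniform on the unit circle. So $\ft=-2h/(\zeta-\beta)$, where $\beta=i-2hG_{pp}$ and $|\beta|^2=1-4h\tau_p$. This gives the statements on $\ft$, and \eqref{kron}.

The part of $\cN_p$ with the factor $|\ft|^2-h/\tau_p$ obviously obeys \eqref{noise}. The other part is
$$2\Re\,\ft\int_{x\ne p}\int_{y\ne p}\bar G_{xy}G_{xp}G_{py}\,(f_xf'_x-f_xf'_y),$$
where arbitrary constants may be subtracted from $f$ and $f'$. For the term $f_xf_y'$ we use $\|G\|\le1$. For the term $f_xf_x'$ we use the Ward identity, which gives $|\int_{y\ne p}\bar G_{xy}G_{yp}|\le2|G_{xp}|$.
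\end{proof}

If $\tau_p=0$, closing $p$ has no effect on the other ports.

We recall the fractional moment bound \cite{am,aw}. If the potentials at $x$ and $y$ are conditionally independent, with densities at most $M$, then $\Ex|G_{xy}|^{1/2}\le CM^{1/2}$. By subharmonicity, closing ports can only increase this expectation. Therefore
\begin{equation}\label{AM}
\Ex|G_{xy}|^{1/2}\le Cg
\end{equation}
for all sites and all configurations below. Moreover, closing a set $U$ gives $G^U=G+G\bT G$, with $\bT=-\alpha+\alpha G^U\alpha$ on $U$. Conditionally on all variables other than $\omega_p',\omega_q'$,
\begin{equation}\label{Tm}
\Pb(|\bT_{pq}|>M)\le CgM^{-1/6}.
\end{equation}

\subsection{Regular points}

We shall construct sets of ports $\cP_0\supset\cP_1\supset\dots\supset\cP_{k_*}$. At level $k$, lengths are measured in units of $K^k$, and there is at most one port in each cell of the unit grid.

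Let $\cW_k$ be the event that all $|w_x|$ and all Green function entries at the levels $0,\dots,k$ are at most $e^{10g}$. By \eqref{AM}, $\Pb(\cW_{k_*}^c)\le e^{-g}$. A quantity is \emph{negligible} at level $k$ if it is at most $\exp(-g^3+10^3kg)$. In passing to the next level, such errors are multiplied only a few times by $e^{25g}$, and we keep calling them negligible. We say that $G$ has \emph{range} $\ell$ at a site $x$ if $G_{xy}$ is negligible for all sites $y$ with $|x-y|>\ell$.

By \eqref{Tm}, closing polynomially many ports $U$ w.h.p.\ changes $G_{xy}$ negligibly whenever $G$ is negligible between $x$ and $U$. We refer to this as \emph{locality}. Also, commuting $G$ with $\1_B$ gives
\begin{equation}\label{contour}
|G_{xy}|\le\sum|G_{xv}||G_{v'y}|\qquad(x\in B,\ y\notin B),
\end{equation}
where $v,v'$ are neighboring sites on opposite sides of $\partial B$. Thus a contour of sites with finite range screens its interior.

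We say that the \emph{Nash inequality} $\mathrm N(B,B')$ holds with constant $A$ if for every $f$ there is a number $c$ such that
\begin{equation}\label{nash}
\int_B\Big(|f-c|-\sqrt{A\,\cE_{B'}(f)/g}\,\Big)_+^2\le A\,\cE_{B'}(f).
\end{equation}
For $\mu\ge0$, it implies
\begin{equation}\label{nash2}
\int_B\mu(f-c)^2\le2A\big(\|\mu\|_\infty+g^{-1}\|\mu\|_1\big)\cE_{B'}(f),\qquad(\osc_Bf)^2\le\frac{16A}h\,\cE_{B'}(f).
\end{equation}
Truncating $f$ to its range of values on $B$ increases no energy. Hence a tiny multiple of $(\sup f-\inf f)^2$, added to $\cE_{B'}(f)$, can be absorbed by means of \eqref{nash2}. This is how tiny and negligible errors in energy inequalities are discarded below.

Extend a function on the ports to the plane by its value at a nearest port. For a rectangle $Q$ and either coordinate direction, let $\partial_Qf$ be the difference of the integrals of this extension over the two opposite sides. It is additive in $Q$. Also put $\fm(Q)=\int_{x\in Q}\int_yP(x,y)|x-y|^2$.

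The parameters at level $k$ are
$$\rho_k=\max\big\{g^{-9a-ka/4},\,g^{-1}(\log g)^{C_0}\big\},\qquad\kappa_k=g^{-9a}+(\log g)^{C_1}\sum_{j<k}\rho_j,$$
$$\rho_0'=g^{-1+2a},\quad\rho_k'=g^{-1}(\log g)^2\ \ (k\ge1),\qquad\sigma_k=c_0g\,e^{-\kappa_k},\qquad\Sigma_k=g(\log g)^{C_0}e^{\kappa_k}.$$
Here $c_0$ is small, and $C_0$ and then $C_1$ are large absolute constants. With $C_*=C_0+C_1+2$, we have $\kappa_k\le1/\log g$ for $k\le k_*$. This requirement is what determines $\xi$.

\begin{definition}
An integer point $z$ is \emph{regular} at level $k$ if the following hold for all sites, ports and squares within distance $10S$ of $z$.
\begin{itemize}
\item[(R1)] Each square of side $R$ contains a port, $G$ has range $R$, $|s_x|\le\frac14$, and $P(x,y)\le\rho_k$.
\item[(R2)] $\la\mu,P\mu\ra\le\rho_k'\|\mu\|_1^2+g^{-a/2}\|\mu\|_2^2$ for $\mu\ge0$ supported in a square of side $S$.
\item[(R3)] $\mathrm N(B,5B)$ holds with $A=(\log g)^2$ for squares $B$ of side between $R$ and $3S$.
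\item[(R4)] Each square $Q$ of side $S$ contains a port with $|s_x|^2\le\kappa_k$. It satisfies $\fm(Q)\le\Sigma_k|Q|$ and, for all $f$,
$$|\partial_Qf|\le\big(|Q|\,\cE_Q(f)/\sigma_k\big)^{1/2}+g^{-3}\big(|Q|\,\cE_{3Q}(f)\big)^{1/2}.$$
\end{itemize}
\end{definition}

The last inequality says that the conductance is at least $\sigma_k$.

\subsection{The construction}

Let $\cP_0$ consist of the marked sites that have no other marked site within distance $1/h$.

Given level $k$, tile the torus by blocks of side $K$, one of them centered at the origin. In the central half of each block, select a port that has $|s_x|^2\le\kappa_k$ and is at distance at least $K/100$ from all irregular points. If there is none, select none. There is one exception: the origin is selected in its block if it is a port, $|s_0|\le\frac18$, and all points within distance $10^3SK$ are regular. The selected ports, called \emph{survivors}, form $\cP_{k+1}$. All other ports are closed.

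Lemmata \ref{init} and \ref{step} below imply that, for points $z_1,\dots,z_j$ at mutual distances at least $10^4S$,
\begin{equation}\label{msa}
\Pb\big(\cW_k\cap\{z_1,\dots,z_j\text{ are irregular at level }k\}\big)\le(2g^{-D})^j .
\end{equation}
Indeed, this holds for $k=0$ by independence. On $\cW_{k+1}$, a point can be irregular at level $k+1$ for only two reasons. Either its neighborhood contains two irregular points of level $k$ at distance at least $10^4S$, or a local event of conditional probability at least $1-g^{-D}$ fails. These local events are conditionally independent for the different $z_i$. By induction, the probability at level $k+1$ is at most $\big((10^4SK)^4(2g^{-D})^2+g^{-D}\big)^j$. This proves \eqref{msa} if $D$ is large.

The variable $s_0$ is a bounded analytic function of each $\omega_p'$ in the lower half plane. It is therefore a martingale under the closing of other ports. Stop the construction when the origin first fails to be selected by the exceptional rule. By the two lemmata, the stopped martingale has $\Ex|s_0|^2\le C\kappa_{k_*}$. Together with \eqref{msa}, this shows that the origin survives to level $k_*$ with probability $1-o(1)$. In that case, it is the only port in the square $\Lambda$ of side $K^{k_*}$ around it, in the original units.

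Let $s^\infty$ be the value of $s_0$ when all other ports are closed, and let $s^\Lambda=\Ex[s^\infty\,|\,\omega_x,\ x\in\Lambda\setminus\{0\}]$. This is the value of $s_0$ for the potential equal to $\lambda\omega_x$ on $\Lambda\setminus\{0\}$, to $-ih$ at $0$, and to $-i\lambda$ outside $\Lambda$. On the survival event, $s^\Lambda$ is determined by the revealed variables. Hence
$$\Ex|s^\Lambda|^2=\Ex\,\overline{s^\Lambda}s^\infty\le C\sqrt{\kappa_{k_*}}+o(1)\to0,$$
uniformly for $E$ in compact subsets of $(-4,4)\setminus\{0\}$.

The potential defining $s^\Lambda$ does not depend on $E$. By the Poisson formula in the spectral parameter and the continuity of $m$, its Green function satisfies $G^\Lambda_{00}(E+i\eta)-m(E)\to0$ in probability, uniformly in $0<\eta\le\lambda$. For $\eta\ge\xi^{-1}$, the Combes--Thomas estimate shows that the operator outside $\Lambda$ affects this entry by $o(1)$. Restoring the original potential at the origin adds $\lambda\omega_0+ih$ to its reciprocal. This proves convergence in probability. Since $\Im G_{00}\ge0$, and its mean converges by Lloyd's formula, it also converges in $L^1$. This establishes Theorem \ref{main}.

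\section{Main Lemmata}

The following two lemmata were used above.

\begin{lemma}\label{init}
For each $z$ there is an event of high probability, depending only on the variables within distance $2\cdot10^3S$ of $z$, with the following property. On its intersection with $\cW_0$, the point $z$ is regular at level $0$, and $|s_x|^2\le\kappa_0$ for the ports within distance $10S$ of $z$.
\end{lemma}

\begin{lemma}\label{step}
Condition on level $k<k_*$, and assume $\cW_k$. Suppose that the irregular points within sup-distance $10^3SK$ of $Kz$ lie in one square of side $2\cdot10^4S$. Then there is an event of high probability, depending only on the ports in this region and on independent auxiliary randomness, with the following property. On its intersection with $\cW_{k+1}$, the point $z$ is regular at level $k+1$, and $s_x$ changes by $\lesssim\rho_k^{1/2}$ at the survivors within distance $10SK$ of $Kz$.
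\end{lemma}

The proof of Lemma \ref{step} rests on two further results. We call a set $\cA$ of polynomially many ports \emph{admissible} if:
\begin{itemize}
\item $|s_x|\le\frac13$ and $P\lesssim\rho_k$ on $\cA$;
\item every $f$ supported in $\cA$ satisfies \eqref{nash} with $B=\cA$, $c=0$, $A\lesssim1$ and the full energy $\cE$;
\item for $\mu\ge0$ supported in $\cA$,
\begin{equation}\label{flat}
\la\mu,P\mu\ra\lesssim\rho_k'\|\mu\|_1^2+g^{-a/2}\|\mu\|_2^2 .
\end{equation}
\end{itemize}

Close a set $U\subset\cA$ one port at a time, in uniformly random order. Let $P_t$ and $\cE_{\chi,t}$ be the kernel and the energy after $t$ steps. On functions of the initial ports, define
$$\widetilde\cE_{\chi,t}(f)=\cE_{\chi,t}(f)+\sum_{p\text{ closed}}h\chi_p\tau_p(f-\Pi f)_p^2 ,$$
where $\tau_p$ and $\Pi$ are taken just before $p$ is closed. Each function $f$ on the remaining ports has an extension $\tilde f$ that annihilates the sum, so that $\widetilde\cE_{\chi,t}(\tilde f)=\cE_{\chi,t}(f)$. Forms will be compared on functions supported in $\cA$.

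\begin{lemma}\label{close}
Let $\cA$ be admissible.

{\rm(i)} W.h.p., at all times, $|\widetilde\cE_t-\cE_0|\le\e\,\cE_0$ with $\e\lesssim\rho_k^{1/2}$. For the remaining ports in $\cA$, the diagonal entries of $G$ change by at most $\e$, the kernel $P_t$ satisfies \eqref{flat}, and
\begin{equation}\label{entry}
P_t(x,y)\lesssim P_0(x,y)+\int_{z\in\cA}P_0(x,z)P_0(z,y)+\rho_k'+g^{-a/2}\rho_k\lesssim\rho_k .
\end{equation}

{\rm(ii)} Suppose also that $G$ initially has range $\ell$ on $\cA$. Suppose that within distance $g^5\ell$ of $U$ all ports belong to $\cA$, and that each square $B$ of side at least $2\ell$ there contains a port outside $U$, satisfies $\mathrm N(B,5B)$ with $A\lesssim1$, and has $\fm(B)\lesssim g|B|$. Then w.h.p.\ $\int_{|y-x|>g^4\ell}P_t(x,y)$ is tiny, for all $t$ and all remaining $x\in\cA$.

{\rm(iii)} Under the assumptions of {\rm(ii)}, let $g^{-D'}\le\chi\le1$ for some fixed $D'$, and let $\log\chi$ have Lipschitz constant $1/(g^6\ell)$. There is a stopping time, w.h.p.\ equal to $|U|$, at which
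$$\widetilde\cE_\chi=\cE_{\chi,0}+M+M',\qquad\Ex M=0,\qquad|M|\lesssim\rho_k^{1/2}\cE_{\chi,0},\qquad|M'|\lesssim g^{-2}\cE_{\chi,0}.$$
\end{lemma}

In the situation of Lemma \ref{step}, fix a square $\cB$ centered at $Kz$, of side between $800SK$ and $1600SK$, whose boundary is at distance at least $SK$ from the irregular points.

\begin{lemma}\label{heal}
There is an absolute power $R_*$ of $g$ with the following property. W.h.p.\ one can find a square $\cH$ of side at most $R_*/100$, containing the irregular points of $\cB$, by examining only the ports in $\cH$. After these ports are closed:
\begin{itemize}
\item[(a)] the ports in $\cB$ form an admissible set;
\item[(b)] $G$ has range $R_*$ in $\cB$, and its rows at distance more than $R$ from $\cH$ have changed negligibly;
\item[(c)] $\mathrm N(B,5B)$ holds with $A\lesssim1$ for squares $B$ of side at least $R_*$ with $5B\subset\cB$.
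\end{itemize}
\end{lemma}

We shall often use the following consequence of regularity. Here $\Omega^+$ denotes the $10S$-neighborhood of $\Omega$, and $F(z)$ is the mean of $f$, extended as above, over the square of side $S$ centered at $z$.

\begin{lemma}\label{coarse}
Let $\Omega$ be a square of polynomial side at least $S$. A smaller square may be removed from it, provided that its distance from the boundary is at least $S$ and at least its own side. If all points of $\Omega^+$ are regular, then $\mathrm N(\Omega,\Omega^+)$ holds with $A\lesssim1$, and for ports $x\in\Omega$,
\begin{equation}\label{F}
(\osc_\Omega F)^2\le C\,\frac{\log g}g\,\cE_{\Omega^+}(f),\qquad|\Pi f(x)-F(x)|^2\lesssim\rho_k\,\cE_{\{x\}^+}(f).
\end{equation}
\end{lemma}

\begin{proof}
The derivatives of $F$ are $S^{-2}\partial_Qf$. Put $M^2=C\cE_{\Omega^+}(f)/g$. By (R4), $\int_\Omega|\nabla F|^2\le M^2$ and $|\nabla F|\le M/S$. Chaining over dyadic squares in the plane gives $\osc_\Omega F\le CM\sqrt{\log g}$.

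Both $F(x)$ and $\Pi f(x)$ are averages of $f$ over the square of side $3S$ around $x$. Their densities are at most $1/g$ and $C\rho_k$, respectively. By (R3) and \eqref{nash2}, both are close to the constant $c$ of that square. This gives the second bound. Covering $\Omega$ by such squares gives the Nash inequality.
\end{proof}

If $f$ vanishes on a square of side $2S$ in $\Omega$, then $F=0$ at its center, and we may take $c=0$.

\section{Proof of Lemma \ref{close}}

Write $\rho=\rho_k$ and $\rho'=\rho_k'$. Let $U_t$ be the part of $U$ that is still open, and $N_t=|U_t|$. Averaging over the next port $p$ turns $h\varphi(p)$ into $N_t^{-1}\int_{U_t}\varphi$, and $\sum_tN_t^{-1}\lesssim1$.

We use Freedman's inequality, in the matrix form of \cite{tr}. Consider a martingale of polynomial dimension whose increments have norm at most $b$. W.h.p.\ its norm stays $\lesssim\sqrt v+b$ as long as its predictable quadratic variation has norm at most $v$.

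\subsection{Energy and entries}

Put $\bar\rho=(\log g)^{C_2}\rho$ and $\e=(\log g)^{C_3}\bar\rho^{1/2}$. We stop when one of the bounds
\begin{equation}\label{stop}
P_t\le\bar\rho\ \text{ on }\cA,\qquad|G_{xx}(t)-G_{xx}(0)|\le\e\ \text{ on }\cA,\qquad|\widetilde\cE_t-\cE_0|\le\e\,\cE_0
\end{equation}
fails. We show that w.h.p.\ all three improve, if $C_2$ and then $C_3$ are large. Before stopping, $\tau\asymp1$ on $\cA$, so that $|\ft|\le C$ and $\Ex|\ft|^2\le Ch$.

\emph{The energy.} By \eqref{kron}, $\widetilde\cE_t$ is a martingale with increments $\cN_p$. By \eqref{nash2}, $\Var_p(f)\lesssim\bar\rho\,\cE_0(f)$. We measure norms relative to $\cE_0$. Then \eqref{noise} shows that the increments are $\lesssim\bar\rho$. The conditional variance, evaluated at $f$, is
$$\lesssim\bar\rho\,N_t^{-1}\int_{U_t}\Var_p(f)\le4\bar\rho\,N_t^{-1}\cE_0(f).$$
Hence $|\widetilde\cE_t-\cE_0|\lesssim\bar\rho^{1/2}\cE_0$.

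\emph{The bound \eqref{flat}.} Let $\Gamma_t=(\tau-P_t)^{-1}$ on the open ports of $\cA$. It has a nonnegative kernel, and
\begin{equation}\label{Gam}
\Gamma=\tau^{-1}+\tau^{-1}P\tau^{-1}+\tau^{-1}P\Gamma P\tau^{-1}.
\end{equation}
Applying \eqref{flat} to $\mu+P\mu$, with $P$ restricted to $\cA$, we find
\begin{equation}\label{flat2}
\|P\mu\|_2^2\lesssim\rho'\|\mu\|_1^2+g^{-a/2}\|\mu\|_2^2 .
\end{equation}
The Nash inequality gives $\la\mu,\Gamma_0\mu\ra\lesssim\|\mu\|_2^2+g^{-1}\|\mu\|_1^2$ by duality. Thus $\Gamma_0-\tau_0^{-1}$ satisfies \eqref{flat}.

Now $\cE_t(f)\ge(1-\e)\cE_0(\tilde f)$, so $\Gamma_t\le(1+2\e)\Gamma_0$ as forms on the open ports. Also $\tau_t=\tau_0+O(\e)$. Using \eqref{Gam} for $\Gamma_t$, we obtain for $\mu\ge0$
\begin{equation}\label{Pt}
\la\mu,P_t\mu\ra\le C\la\mu,(\Gamma_0-\tau_0^{-1})\mu\ra+C\e\|\mu\|_2^2 .
\end{equation}
Hence $P_t$ satisfies \eqref{flat} and \eqref{flat2}. The logarithmic factors in them do not depend on $C_2$ or $C_3$.

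\emph{The entries.} The martingale $G_{xy}$ has increments at most $C\bar\rho$. Its conditional variance is at most $CN_t^{-1}Z_{xy}$, where
$$Z_{xy}=\int_{z\in U_t}P_t(x,z)P_t(z,y)\le C\bar\rho .$$
This improves the diagonal bound in \eqref{stop}.

For $x\ne y$ we need more. Removing $z=p$ decreases $Z_{xy}$. The part of the remaining increment that is linear in $\ft$ is
$$2\Re\,\ft\,G_{xp}\int_{z\ne p}G_{pz}\varphi_z,\qquad\varphi_z=\bar G_{xz}P_t(z,y)\1(z\in U_t\setminus\{x\}),$$
plus the same term with $x$ and $y$ exchanged. We have $\|\varphi\|_2\le C\bar\rho$ and $\|G\|\le1$. So this part has size at most $C\bar\rho^{3/2}$, and conditional variance at most $CN_t^{-1}\bar\rho^3$.

The terms of higher order are bounded by
$$C|\ft|^2\int_{z\in U_t}P_t(p,z)\Big[P_t(x,z)P_t(p,y)+P_t(x,p)P_t(z,y)+P_t(x,p)P_t(p,y)P_t(p,z)\Big].$$
This is at most $C\bar\rho^2$. Apply \eqref{flat} to $\mu=\1_{U_t}(P_t(x,\cdot)+P_t(y,\cdot))$, which has $\|\mu\|_1\le C$ and $\|\mu\|_2^2\le C\bar\rho$. It shows that the conditional mean is $\lesssim N_t^{-1}(\rho'+g^{-a/2}\bar\rho)$. Therefore
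$$Z_{xy}(t)-Z_{xy}(0)\lesssim\rho'+g^{-a/2}\bar\rho .$$
Freedman's inequality for $G_{xy}$ now gives \eqref{entry}, and improves the first bound in \eqref{stop}. This proves (i).

\subsection{The range}

We first show that, for $x\in U_t$,
\begin{equation}\label{base}
\int_{|y-x|>g^3\ell}P_t(x,y)\le g^{-a}.
\end{equation}
Let $\phi(y)=\min\{|y-x|/(g^3\ell),1\}$. Let $u$ agree with $\phi$ outside $U$ and be harmonic on $U$ for the initial network. Then $0\le u\le1$ and $\cE_0(u)\le\cE_0(\phi)\lesssim g$.

We claim that $|u-\phi|\le1/g$. Put $\nu_y=\int_{y'}P_0(y,y')|y-y'|^2$. If $v$ is supported in $U$, then \eqref{nash2} on squares of side $2\ell$ gives
$$\sup v^2\lesssim h^{-1}\cE_0(v),\qquad\int\nu v^2\lesssim gh^{-1}\ell^2\,\cE_0(v).$$
Fix $y_0\in U$, and let $\theta(y)=\exp(-\min\{|y-y_0|/(g\ell),(\log g)^2\})$ and $v=\theta(u-\phi)$. Since $\cE_0(u,\theta v)=0$,
$$\cE_0(v)=-\cE_0(\phi,\theta v)+\frac12\iint P_0(y,y')(u-\phi)_y(u-\phi)_{y'}(\theta_y-\theta_{y'})^2 .$$
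The last term is at most $C(g\ell)^{-2}\int\nu v^2=o(\cE_0(v))$. The first is at most $C\cE_{\theta^2,0}(\phi)^{1/2}\cE_0(v)^{1/2}$. So $\cE_0(v)\le C\cE_{\theta^2,0}(\phi)\lesssim g^{-3}$, which proves the claim.

Now let $b_t=(\tau-P_t)u$ on $U_t$, so that $b_0=0$. For $f$ supported in $U_t$ we have $\la b_t,f\ra=\widetilde\cE_t(u,\tilde f)$ and $\cE_0(u,\tilde f)=0$. Part (i) therefore gives $\|b_t\|_2^2\lesssim\rho g$.

Closing $p$ changes $b(y)$ by $h\tau_p^{-1}P(y,p)b(p)$, plus the centered term
$$2\Re\,\ft\,G_{yp}\int_{y'\ne p}G_{py'}\bar G_{yy'}(u_y-u_{y'})+\big(|\ft|^2-h/\tau_p\big)P(y,p)\int_{y'}P(p,y')(u_y-u_{y'}).$$
As before, this has size $\lesssim\rho^{1/2}$ and conditional variance $\lesssim N_t^{-1}\rho$. Hence
$$|b_t(y)|\lesssim\rho^{1/2}+\sum_{t'<t}N_{t'}^{-1}\int_{p\in U_{t'}}P_{t'}(y,p)|b_{t'}(p)| .$$
Iterate this inequality $\lceil3/a\rceil+1$ times. By \eqref{flat2}, the resulting product of kernels has rows of squared $L^2$ norm $\lesssim\rho'$. Thus $|b_t|\lesssim\rho^{1/2}+(\rho'\rho g)^{1/2}$, which is at most $g^{-3a}$. Since $P_tu(x)=\tau_xu_x-b_t(x)$, and $u\ge\frac12$ at distance more than $g^3\ell$, we obtain \eqref{base}.

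To amplify \eqref{base}, let $d(x,y)=\min\{|x-y|/(g^3\ell),g\}$ and $M_j(p)=\int_yP_t(p,y)d(p,y)^j$. For a large integer $n$, let $\Phi_t=\iint P_t\,d^n$, taken over the pairs with at least one port in $\cA$. We have
$$d(x,y)^n\le d(x,p)^n+d(p,y)^n+C_n\big(d(x,p)^{n-1}d(p,y)+d(x,p)d(p,y)^{n-1}\big).$$
In \eqref{kron}, the first two terms cancel against the edges removed with $p$. So closing $p$ raises $\Phi$ in the mean by at most $C_nhM_{n-1}(p)M_1(p)$.

Stop also when \eqref{base} fails or $\Phi_t>g^{D_1}$. Before that,
$$M_1(p)\le C+\int_1^g\min\{g^{-a},g^{D_1+1}j^{-n}\}\,dj\le C,$$
if $n$ is large in terms of $D_1$. Using $M_{n-1}\le M_n/\log g+C(\log g)^{n-1}$, we get
$$\Ex[\Phi_{t+1}\,|\,\text{past}]\le\Big(1+\frac{C_n}{N_t\log g}\Big)\Phi_t+\frac{C_n(\log g)^{n-1}|U|}{N_t}.$$
The maximal inequality gives $\Pb(\sup_t\Phi_t>g^{D_1})\le g^{1-D_1}|\cA|$ for large $g$. On the complement, the integral in (ii) is at most $g^{D_1+1-n}$. Choosing first $D_1$ and then $n$ large proves (ii).

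\subsection{Weights}

We stop when the bounds in (i) or (ii) fail, or when $|\widetilde\cE_{\chi,t}-\cE_{\chi,0}|>\e\,\cE_{\chi,0}$, with $C_3$ enlarged if necessary. Since $\sup f^2\le g^{D'+1}\cE_{\chi,0}(f)$, the part of the row of $p$ beyond distance $g^4\ell$ causes only tiny errors. Within this distance, $\hat\chi=\chi-\chi_p$ is at most $Cg^{-2}\chi_p$ in modulus. By \eqref{nash2} on a square around $p$,
$$\chi_p\Var_p(f)\lesssim\rho\,\cE_{\chi,0}(f),\qquad\chi_p\sup_{|x-p|\le g^4\ell}|f_x-f_p|^2\lesssim h^{-1}\cE_{\chi,0}(f).$$

For any network, $2\cE_\chi(f,f')=\cE(f,\chi f')+\cE(\chi f,f')-\cE(ff',\chi)$. Normalizing $f_p=f_p'=0$, the noise in $\cE_\chi$ is therefore
$$\chi_p\cN_p(f,f')+\tfrac12\big[\cN_p(f,\hat\chi f')+\cN_p(\hat\chi f,f')-\cN_p(ff',\hat\chi)\big].$$
In the bracket, we apply \eqref{noise} and bound $\hat\chi$ and $f'$ by their suprema near $p$. It follows that the noise has norm $\lesssim\rho$ relative to $\cE_{\chi,0}$, and that it is
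$$\lesssim(|\ft|+h)\big(\chi_pe_p(f)\cdot\rho\,\cE_{\chi,0}(f')\big)^{1/2}.$$
These are the bounds used for $\chi=1$.

The mean increment of $\widetilde\cE_\chi$ for given $p$ vanishes if $\chi$ is constant. It is therefore at most $Cg^{-2}h\chi_pe_p(f)$ in modulus. Its average over $p$ is at most $Cg^{-2}N_t^{-1}\cE_{\chi,0}(f)$. Let $M'$ be the sum of these averages, and $M$ the remaining martingale. Freedman's inequality shows that w.h.p.\ no stopping occurs. At the stopping time, the bound on $M$ holds surely, because the increments are small. This proves (iii).

\section{Proof of Lemma \ref{heal}}

If $\cB$ contains no irregular point, we take $\cH$ empty and use Lemma \ref{coarse}. Otherwise, translate the center of the irregular square to $0$. By \eqref{contour}, $G$ is negligible between this square and all sites outside $\cB$.

We try $2D$ candidates for $\cH$, of the form $\{|x|_\infty\le t\}$ with $3r\le t\le4r$. Here $r=5^jr_0$, $1\le j\le2D$, and $r_0$ is a power of $g$ fixed below. We put $R_*=gr_0$, and take the first candidate for which (a)--(c) hold.

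Fix $r$. The ports in $\cB$ with $|x|_\infty>r/2$ form an admissible set, by (R1), (R2) and Lemma \ref{coarse}. Let $Y_0$ be the set of ports with $|x|_\infty\le r$, and $O_t$ the set of those with $|x|_\infty>t$. Put $\ell=r/g^6$. In the zone $r<|x|_\infty\le2r$, choose a set $J$ of at most $Cg^{12}$ ports, so that each square of side $2\ell$ near the zone contains a port of $J$ or a port outside the zone. Let $Y=Y_0\cup J$. We denote by $G^t$ the Green function after closing the ports with $|x|_\infty\le t$ that are not in $Y$.

\emph{Screening.} By Lemma \ref{close}(ii), $\iint_{Y_0\times O_t}P^t$ is w.h.p.\ tiny for $t=2r$. By \eqref{kron}, it is a supermartingale for $t\ge2r$. So w.h.p.\ it remains tiny. The exterior thus communicates with $Y$ only through the small set $J$.

\emph{Dilution.} Let $\mu_x=\int_{y\in Y}P^t(x,y)$ for $x\in O_t$, and $\mathcal C(t)=\int_{O_t}\mu=\cE^t(\1_Y)$. Then $\Ex\mathcal C(2r)\le|J|+1$. Take $f=\1_Y+h\mu\1_{O_t\setminus O_{t+R}}$. Since $\mu\le\tau\le1/4h$, expanding $\cE^t(f)$ and using \eqref{kron} gives
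$$\Ex[\mathcal C(t+R)\,|\,G^t]\le\cE^t(f)\le\mathcal C(t)-h\int_{O_t\setminus O_{t+R}}\mu^2 .$$
Summing over layers, we find a radius $t\in[3r,4r]$, determined by level $k$, for which the last term has mean at most $C|J|R/r$. This is our candidate. With probability at least $1-1/g$,
\begin{equation}\label{dil}
\mu_x^2\le g^2|J|R/r\qquad(x\in O_t\setminus O_{t+R}).
\end{equation}
Beyond this layer, $\mu$ is negligible by locality.

\emph{Closing $Y$.} We now obtain $G^\cH=G^t+G^t\bT G^t$. By \eqref{Tm}, all entries of $\bT$ are w.h.p.\ polynomially bounded. Moreover, conditionally on all variables outside $J$, with probability at least $1-1/g$,
\begin{equation}\label{weg}
|\bT_{pq}|\le g^{C_4}\qquad(p,q\in J),
\end{equation}
with an absolute $C_4$. The terms involving $Y_0$ are tiny by screening. So \eqref{dil} and \eqref{weg} give, for an absolute $C_5$,
\begin{equation}\label{small}
\|G^\cH_{x\,\cdot}-G^t_{x\,\cdot}\|_{L^2(O_t)}\le g^{C_5}r^{-1/4}\le S^{-4}\qquad(x\in O_t).
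\end{equation}
The last inequality, together with $r_0\ge g^6S$, fixes $r_0$.

Conditionally on the variables with $|x|_\infty\le r$, the events \eqref{dil} and \eqref{weg} fail with probability at most $2/g$. These variables determine the corresponding events for all earlier candidates. Hence w.h.p.\ some candidate satisfies \eqref{small}.

\emph{Conclusion.} Property (b) follows from locality. Lemma \ref{close}(i) applies to $G^t$. Together with \eqref{small}, it gives the bounds on $s_x$ and $P$, and \eqref{flat}. It remains to prove the Nash inequalities.

Let $\Xi=O_t\setminus O_{t+100S}$, and let $v$ be supported in $\Xi$. We have $\cE^t(v)\ge\frac12\cE(\tilde v)$, where $\cE$ is the energy at level $k$. The function $\tilde v$ vanishes on $O_{t+100S}$. So \eqref{nash2}, on squares of side $CS$ along $\Xi$, gives $\|v\|_2^2\lesssim S^2\cE^t(v)$. By \eqref{small} and Schur's test, $|\cE^\cH(v)-\cE^t(v)|\le S^{-3}\|v\|_2^2$. Thus $\cE^\cH(v)\ge\frac14\cE(\tilde v)$. Consequently $v$ satisfies \eqref{nash} for $\cE^\cH$, with $c=0$ and $A\lesssim1$.

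Let now $\Omega$ be a square containing $\cH$ well inside. Lemma \ref{coarse} applies to $\Omega\setminus\{|x|_\infty\le t+50S\}$, where the network is unchanged. For given $f$, let $f_1$ be the positive part appearing in \eqref{nash} for this domain, regarded as a function on all ports. Put $v=f_1\1_\Xi$. Then
$$\cE^\cH(v)\le C\cE^\cH_\Xi(f)+C\int_{\Omega\setminus\Xi}f_1^2\lesssim\cE^\cH_{\Omega^+}(f).$$
Adding the inequalities for $f$ and for $v$ gives $\mathrm N(\Omega,\Omega^+)$. Every square $B$ in (c) lies in a square $\Omega\subset2B$ that either contains $\cH$ well inside or stays away from it. This proves (c). Taking $\Omega$ slightly larger than $\cB$ completes the proof of (a).

\section{Proof of Lemma \ref{step}}

We close the ports in $\cH$ and condition on the result, which we call the \emph{base} configuration. Each block near $Kz$ has a survivor, by (R4). The survivors are far from $\cH$, and at distance at least $K/2$ from each other. The ports near $\cH$ contribute at most $CR_*^4$ to $\fm$. Hence
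\begin{equation}\label{mbase}
\fm(Q)\le(1+g^{-2})\Sigma_k|Q|
\end{equation}
for squares $Q$ of side at least $K$ in $\cB$. So Lemma \ref{close} applies with $\ell=K$, to any set $U$ of non-survivors within distance $300SK$ of $Kz$. Primes will refer to the global configuration at level $k+1$.

\subsection{Comparison with local configurations}

For a base port $x$, let $U_x$ be the set of non-survivors within distance $2g^4K$. Apply Lemma \ref{close}(ii) to $U_x\setminus\{x\}$. If $x\in U_x$, then close $x$, which multiplies its row by a bounded factor. We find that $G^{U_x}_{xp}$ is tiny for the open ports $p$ with $|p-x|>g^4K$. By locality, it is negligible beyond distance $3g^4K$.

In the resolvent identity
$$G'_{xy}=G^{U_x}_{xy}-\sum_pG^{U_x}_{xp}\,\alpha_p\,G'_{py},$$
the sum runs over the other non-survivors. W.h.p.\ $\alpha_p$ is polynomially bounded in $\cB$. So on $\cW_{k+1}$, for all sites $y$ with $|x-y|>3g^4K$,
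$$|G'_{xy}|\le e^{-1}\max_{|p-x|\le3g^4K}|G'_{py}|+\text{negligible}.$$
After $g^4$ iterations, we see that $G'$ has range $RK/4$ at the base ports within distance $200SK$ of $Kz$. The resolvent identity relative to level $k$ extends this, with range $RK/2$, to the sites away from $\cH$. The sites near $\cH$ are covered by \eqref{contour}.

Finally, $G'=G^U-G'\alpha G^U$. So the row of a survivor $x$ is the same for $G'$ and $G^U$, up to negligible errors, if $U$ contains all non-survivors within distance $RK$ of $x$. We may therefore verify the remaining properties in local configurations.

\subsection{Verification of (R1)--(R3)}

Let $U$ consist of the non-survivors within distance $100SK$ of $Kz$. We verify these properties within distance $50SK$.

For distinct survivors, the first two terms in \eqref{entry} are negligible. Hence $P'\lesssim\rho_k'+g^{-a/2}\rho_k$, and so $P'\le\rho_{k+1}$. Also $s_x$ changes by $\lesssim\rho_k^{1/2}$. This gives (R1).

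For (R2), let $\mu\ge0$ be supported on the survivors. The middle term of \eqref{Gam} for $\Gamma_0$ is negligible on $\mu$. We estimate the last term by duality. Let $f$ be supported in $\cB$, and apply Lemma \ref{coarse} to a slightly larger square with a neighborhood of $\cH$ removed. The sets $\{x\}^+$ are disjoint for distinct survivors. So \eqref{F} gives, in the base configuration,
$$\la\mu,\Pi f\ra\le\Big(C\sqrt{\tfrac{\log g}g}\,\|\mu\|_1+g^{-a}\|\mu\|_2\Big)\cE(f)^{1/2}.$$
Together with \eqref{Pt}, this proves (R2) at level $k+1$.

For (R3), take a square $B$ of side between $RK$ and $3SK$. Choose a weight as in Lemma \ref{close}(iii) that equals $1$ on $3B$ and is tiny outside $5B$. Given $f$ on the survivors, truncate it to its range of values on $B$, and subtract one of these values. Replace it by zero on the open ports outside $6B$. Up to a tiny error, the base energy of the extension satisfies $\cE_{3B}(\tilde f)\le2\cE'_{5B}(f)$.

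Let $F$ be the local mean of $\tilde f$. On the survivors in $B$, write
$$f=F+(f-\Pi\tilde f)+(\Pi\tilde f-F).$$
Since $|f-\Pi\tilde f|_x^2\le Ce_x(\tilde f)$, the bound \eqref{F} shows that the last two terms have squared $L^2$ norm at most $C\cE_{3B}(\tilde f)$. It also bounds the oscillation of $F$. This gives $\mathrm N(B,5B)$ with $A=C\log g$.

The constants obtained in (R2) and (R3) depend only on the bound $\sigma_k\ge cg$. Thus logarithmic losses do not accumulate over the levels.

\subsection{Verification of (R4)}

From now on we use the units of level $k+1$. Tiling by squares of side about $R$ and using \eqref{nash2}, we see that each rectangle $Q$ with both sides at least $R$ satisfies
\begin{equation}\label{crude}
|\partial_Qf|\lesssim\big(|Q|\,\cE'_{Q^\sharp}(f)/h\big)^{1/2}.
\end{equation}
Here $Q^\sharp$ is the $20R$-neighborhood of $Q$.

Tile the plane by squares $Q$ of side $g^{30}$. For one tile, let $Q^-$ be a concentric square at distance about $3R$ from $\partial Q$, whose side is a multiple of $S/K$. Let $\chi$ be a weight that equals $1$ on the $R$-neighborhood of $Q^-$ and is tiny outside $Q$. Let $U$ be the set of non-survivors in $3Q$.

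In the base configuration, we have
\begin{equation}\label{cbase}
(\partial_{Q^-}f)^2\le(1+g^{-2})\,\sigma_k^{-1}|Q|\,\cE_{\chi,0}(f).
\end{equation}
To see this, sum (R4) over the level $k$ squares tiling $Q^-$, and use the Schwarz inequality. For the squares near $\cH$, use Lemma \ref{heal}(c) and \eqref{nash2} instead. Their contribution to $\partial_{Q^-}f$ is $\lesssim K^{-1}R_*^2h^{-1/2}\cE_{\chi,0}(f)^{1/2}$, which is harmless.

Let $Y_Q$ be the best constant in the inequality $(\partial_{Q^-}f)^2\le Y_Q|Q|\,\widetilde\cE_\chi(f)$, at the stopping time of Lemma \ref{close}(iii). Thus $Y_Q|Q|$ is the inverse form of $\widetilde\cE_\chi$, evaluated at a fixed linear functional. For symmetric matrices with $\|B\|\le\frac12$, we have $(1+B)^{-1}\le1-B+2B^2$. Since $\Ex M=0$, it follows that
\begin{equation}\label{key}
Y_Q\le2/\sigma_k,\qquad\sigma_k\,\Ex Y_Q-1\lesssim\rho_k .
\end{equation}
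This is the estimate that fixes the exponent in $\xi$.

Apply the defining inequality of $Y_Q$ to $\tilde f$, where $f$ is a function on the survivors, cut off as before outside $2Q$. On $\partial Q^-$, the extensions from the base ports and from the survivors differ by oscillations of $\tilde f$ over squares of bounded side. By Lemma \ref{heal}(c), this changes $\partial_{Q^-}$ by $\lesssim(g^{30}\cE_{\chi,0}(\tilde f)/h)^{1/2}$. On $Q\setminus Q^-$ we use \eqref{crude}. We conclude that w.h.p., for all $f$,
\begin{equation}\label{tile}
|\partial_Qf|\le\big(Y_Q|Q|\,\cE'_Q(f)\big)^{1/2}+g^{-9}\big(|Q|\,\cE'_{10Q}(f)\big)^{1/2}.
\end{equation}

Conditionally on the base configuration, the $Y_Q$ are independent when the squares $3Q$ are disjoint. A square of side $S$ contains about $g^{20}$ tiles. By Hoeffding's inequality, w.h.p.\ their average exceeds its mean by at most $g^{-3}/\sigma_k$. So it is at most $1/\sigma_{k+1}$, by \eqref{key}. Sum \eqref{tile} over the tiles, and use \eqref{crude} on the remaining boundary strips, of width $O(g^{30})$. This gives the inequality for $\partial_Q$ in (R4).

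The other two statements are averaged in the same way. Apply Lemma \ref{close}(iii) to the two coordinate functions, cut off where $\chi$ is tiny. By \eqref{mbase}, $\fm'(Q^-)/|Q|$ is w.h.p.\ at most a local variable that is bounded by $2\Sigma_k$ and has mean at most $(1+g^{-3/2})\Sigma_k$. The margin contributes $\fm'(Q\setminus Q^-)\le CR^3g^{30}=Cg^{-3}|Q|$. Covering a square of side $S$ by tiles gives the bound with $\Sigma_{k+1}$.

Lastly, pick a survivor $x\ne0$ near the center of each tile. Since $s_x$ is a bounded martingale, Lemma \ref{close}(i) gives $\Ex|s_x'|^2-\kappa_k\lesssim\rho_k$ in the local configuration. So w.h.p.\ the average over the tiles in a square of side $S$ is at most $\kappa_{k+1}$. This proves Lemma \ref{step}.

\section{Proof of Lemma \ref{init}}

Let $G^0=G^0(E+i\lambda)$. For $E\in I$, the Fermi curve is smooth and strictly convex. The usual stationary phase asymptotics, cf.\ \cite{sv}, give
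$$|G^0_{xy}(E+i\eta)|\le C(1+|x-y|)^{-1/2}\ \ (\eta>0),\qquad|G^0_{xy}|^2\ge c/g\ \ (C\le|x-y|\le10g).$$
For $\eta\ge\lambda$, these kernels are tiny beyond distance $g(\log g)^2$, by the Combes--Thomas estimate. The operator $|G^0|$ is bounded by $C\sum_j\Im G^0(E+i2^j\lambda)$, with $O(\log g)$ terms.

Let $\cB_0$ be the square of side $2\cdot10^3S$ around $z$. Call a marked site \emph{clustered} if it is not a port. Elementary counting shows that w.h.p., in $\cB_0$:
\begin{itemize}
\item each square of side $g$ contains $\asymp g/h$ ports, and each disc of radius $r$ contains $\lesssim1+\lambda r^2/h$ ports;
\item each disc of radius $g(\log g)^2$ contains at most $g^{1/20}$ clustered sites;
\item each disc of radius $g^{1/2}$ contains at most $n_0$ clustered sites, where $n_0$ depends only on $D$.
\end{itemize}
For the last two statements, note that close pairs of marked sites have density $O(g^{-2}h^{-4})$.

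\subsection{Clusters}

The potential at the clustered sites may be large, so we need a bound that holds for all its values.

Let $q$ be supported in a lattice square $B$. Then $\la q,\Im G^0(E+i0)q\ra=0$ if and only if $\hat q$ vanishes on the Fermi curve. The Laurent polynomial $z_1+z_1^{-1}+z_2+z_2^{-1}-E$ is irreducible for $E\ne0$, since its discriminant in $z_2$ is not a square. So the condition is equivalent to $q=(H_0-E)\phi$, with $\phi$ supported in the interior of $B$. On the orthogonal complement of such $q$, the form is bounded below by a constant depending only on $I$ and the side of $B$.

Join clustered sites at distance at most $g^{1/4}$. Each component has at most $n_0$ points. Fix a rapidly increasing sequence of constants $d_1\ll d_2\ll\dots\ll d_{n_0^2+1}$. For each component, some interval $(d_i,d_{i+1}]$ contains none of its mutual distances. We cover that component by squares of side $2d_i$, at mutual distances at least $d_{i+1}/2$.

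Let $\cX$ be the union of all these squares. Let $\mathcal K$ be the space of the functions $(H_0-E)\phi$ with $\phi$ supported in their interiors. By Schur's test, the blocks of $G^0$ between distinct squares are small compared with the lower bounds above. Hence
\begin{equation}\label{Xb}
\Im G^0\ge c\ \text{ on }\ell^2(\cX)\ominus\mathcal K,\qquad\|\1_\cX|G^0|\1_\cX\|\lesssim1 .
\end{equation}

\subsection{Perturbation theory}

Define a background potential $w^b$. It equals $X_x-ih\1(x\text{ is marked})$ on $\cB_0\setminus\cX$, zero on $\cX$, and $-i\lambda$ elsewhere.

The variables $X_x-ih\1(x\text{ is marked})+i\lambda$ are independent and centered, except at the origin. They have variance at most $C\lambda h$, and w.h.p.\ size $\lesssim h$. Also $|G^0|_{xx}\lesssim1$ and $\|G^0\|\le g$. By the matrix Bernstein inequality \cite{tr}, and by \eqref{Xb} for the change on $\cX$, the operator $|G^0|^{1/2}(w^b+i\lambda)|G^0|^{1/2}$ has norm $\lesssim h^{1/2}$. So the background Green function is
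\begin{equation}\label{bg}
G^b=G^0+|G^0|^{1/2}M|G^0|^{1/2},\qquad\|M\|\lesssim h^{1/2}.
\end{equation}
Taking imaginary parts of the same operator gives $\||G^0|^{1/2}h\1_{\cP_0\cap\cB_0}|G^0|^{1/2}\|\le2$. Moreover, the lower bound in \eqref{Xb} holds for $G^b$.

Let $G$ be obtained by restoring the level $0$ potential $w$ on $\cX$. For $f$ supported outside $\cX$, we have $Gf=G^bf+G^bq$, where $q=-w\1_\cX Gf$. Since $\Im w\le0$,
$$\Im\la q,G^bq\ra\le-\Im\la q,G^bf\ra .$$
Decompose $q=q_1+(H_0-E)\phi$, with $q_1\perp\mathcal K$. As $w^b=0$ on $\cX$, we have $G^b(H_0-E)\phi=\phi$, and $\phi$ drops out of both sides. Therefore
$$Gf=G^bf+G^bq_1\ \text{ outside }\cX,\qquad\|q_1\|_{\ell^2}\le C\|\1_\cX G^bf\|_{\ell^2}.$$

A port $x$ is at distance at least $1/2h$ from $\cX$, so $\|\1_\cX G^b\delta_x\|_{\ell^2}^2\lesssim h$. With \eqref{Xb} and \eqref{bg}, we obtain for ports in $\cB_0$
\begin{equation}\label{pert}
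|G_{xy}-G^0_{xy}|^2\lesssim h,\qquad\int_{y\in\cB_0}|G_{xy}-G^0_{xy}|^2\lesssim h .
\end{equation}
We also obtain $\|\1_{\cX^c}G\1_{\cX^c}\|\lesssim g$.

Apply the Combes--Thomas argument with weights that are constant near each square of $\cX$. It shows that $G$ decays exponentially outside $\cX$, on a length $\lesssim g$. On $\cW_0$, the resolvent identity then shows that the global Green function at level $0$ agrees with $G$, up to negligible errors, on $\frac12\cB_0\setminus\cX$. It has range $R$ near $z$, where we use \eqref{contour} for the sites in $\cX$.

\subsection{Regularity}

Ports are $1/h$ apart. So \eqref{pert} gives (R1) and $|s_x|^2\le\kappa_0$. The decay of $G$ gives $\fm(Q)\lesssim g|Q|$.

For (R2), use $P\le2|G^0_{xy}|^2+2|G_{xy}-G^0_{xy}|^2$. The first kernel is at most $Cg^{-1+a}$ at distances above $g^{1-a}$. The rest of it, and the second kernel, have row integrals $\lesssim g^{-a}$.

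Finally, tile the plane by squares $B$ of side $g$, each of measure $\asymp g$. On two adjacent tiles, $P(x,y)\ge c/g-|G_{xy}-G^0_{xy}|^2$ for $x\ne y$. By \eqref{pert} and Schur's test, the mean $f_B$ over a tile satisfies
$$\int_B(f-f_B)^2+g\,(f_B-f_{B'})^2\le C\,\cE_{B\cup B'}(f).$$
The discrete Sobolev inequality in the plane, applied to the means $f_B$, gives (R3) with $A=C\log g$. Summing the differences $f_B-f_{B'}$ gives the inequality for $\partial_Q$ in (R4), for small $c_0$. The tiles meeting $\partial Q$ contribute only to its error term. This proves Lemma \ref{init}.

\begin{thebibliography}{99}

\bibitem{aalr} E. Abrahams, P. W. Anderson, D. C. Licciardello, T. V. Ramakrishnan, \emph{Scaling theory of localization: absence of quantum diffusion in two dimensions}, Phys. Rev. Lett. 42 (1979), 673--676.

\bibitem{am} M. Aizenman, S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Commun. Math. Phys. 157 (1993), 245--278.

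\bibitem{aw} M. Aizenman, S. Warzel, \emph{Random Operators}, Graduate Studies in Mathematics 168, AMS, 2015.

\bibitem{bdh} A. Black, R. Drogin, F. Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, arXiv:2506.06468.

\bibitem{bu} M. B\"uttiker, \emph{Role of quantum coherence in series resistors}, Phys. Rev. B 33 (1986), 3020--3026.

\bibitem{ch1} T. Chen, \emph{Localization lengths and Boltzmann limit for the Anderson model at small disorders in dimension 3}, J. Stat. Phys. 120 (2005), 279--337.

\bibitem{ch2} T. Chen, \emph{Convergence in higher mean of a random Schr\"odinger to a linear Boltzmann evolution}, Commun. Math. Phys. 267 (2006), 355--392.

\bibitem{esy} L. Erd\H os, M. Salmhofer, H.-T. Yau, \emph{Quantum diffusion for the Anderson model in the scaling limit}, Ann. Henri Poincar\'e 8 (2007), 621--685.

\bibitem{ey} L. Erd\H os, H.-T. Yau, \emph{Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation}, Comm. Pure Appl. Math. 53 (2000), 667--735.

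\bibitem{ks} R. Kyng, S. Sachdeva, \emph{Approximate Gaussian elimination for Laplacians: fast, sparse, and simple}, arXiv:1605.02353.

\bibitem{ly} X. Lai, F. Yang, \emph{Localization lengths for two-dimensional random band matrices: exponential lower bounds}, arXiv:2609.24426.

\bibitem{la} Y. Last, \emph{Quantum dynamics and decompositions of singular continuous spectra}, J. Funct. Anal. 142 (1996), 406--445.

\bibitem{ll} P. Lloyd, \emph{Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states}, J. Phys. C 2 (1969), 1717--1725.

\bibitem{oa1} OpenAI, \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint (2026), github.com/openai/math.

\bibitem{oa2} OpenAI, \emph{Pure-point spectrum for the two-dimensional Anderson model at every positive disorder}, preprint (2026), github.com/openai/math.

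\bibitem{sa} C. Sabot, \emph{On a strange similarity between the $H^{2|2}$-model and the Anderson model with Cauchy potential}, arXiv:2611.27863.

\bibitem{ssw} W. Schlag, C. Shubin, T. Wolff, \emph{Frequency concentration and location lengths for the Anderson model at small disorders}, J. Anal. Math. 88 (2002), 173--220.

\bibitem{sv} W. Shaban, B. Vainberg, \emph{Radiation conditions for the difference Schr\"odinger operators}, Appl. Anal. 80 (2001), 525--556.

\bibitem{tr} J. A. Tropp, \emph{Freedman's inequality for matrix martingales}, Electron. Commun. Probab. 16 (2011), 262--270.

\bibitem{yy} F. Yang, J. Yin, \emph{Delocalization and bulk universality for finite-volume Anderson models at weak disorder}, arXiv:2612.36895.

\end{thebibliography}

\end{document}
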